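\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]

\newtheorem*{bq}{Bose-Qvist Theorem}
\newtheorem*{ast}{Additive Structure Theorem}

\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GF}{GF}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Unavoidable Triangles in Matroids over Large Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for each fixed $r\ge 14$, a simple triangle-free $\GF(p)$-representable matroid of rank $r$ has $o(p^{r-2})$ points as the prime $p$ tends to infinity. Equivalently, caps in $\PG(n,p)$ have $o(p^{n-1})$ points when $n\ge 13$. Thus the classical upper bound on caps, which conics and ovoids meet asymptotically, has the wrong order of magnitude in these dimensions. The result extends to $\GF(p^h)$ for fixed $h$ and $r\ge 4h+10$.
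\end{abstract}

\maketitle

\sloppy

\section{Introduction}

A \emph{cap} is a set of points in a projective geometry with no three collinear. In 1947, Bose~\cite{Bose} asked how large a cap can be. He and Qvist~\cite{Qvist} found the answer in three dimensions.

\begin{bq}
For each prime power $q>2$, the largest caps in $\PG(3,q)$ have $q^2+1$ points.
\end{bq}

Let $m(r,q)$ be the largest size of a cap in $\PG(r-1,q)$, or, equivalently, of a simple triangle-free $\GF(q)$-representable matroid with rank at most $r$. Geometers denote this number by $m_2(r-1,q)$. Contracting an element of such a matroid leaves a simple matroid, so
$$m(r,q)\le 1+\frac{q^{r-1}-1}{q-1}=(1+o(1))\,q^{r-2}\qquad\text{as }q\to\infty.$$
This is asymptotically tight in ranks three and four. It is a long-standing problem whether $q^{r-2}$ is the correct order of magnitude in higher rank, where the known constructions have only about $q^{2(r-1)/3}$ points; see the survey of Hirschfeld and Storme~\cite{HS}.

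Geometric arguments, such as those of Nagy and Sz\H{o}nyi~\cite{NS} and of Storme, Thas and Vereecke~\cite{STV}, improve the bound by at most a constant factor. The Fourier-analytic bounds of Meshulam~\cite{Meshulam} and of Bierbrauer and Edel~\cite{BE}, and the exponential bound of Ellenberg and Gijswijt~\cite{EG}, are much stronger when the rank is large compared with the field. When the rank is fixed and the characteristic grows, however, they do not lower the order of magnitude. To our knowledge, there was no $r$ for which $m(r,p)=o(p^{r-2})$ had been proved for primes $p$. We prove this for every $r\ge 14$.

\begin{theorem}\label{main}
For all integers $h\ge 1$ and $r\ge 4h+10$ and each real $\eps>0$, if $p$ is a sufficiently large prime and $q=p^h$, then every simple rank-$r$ $\GF(q)$-representable matroid with at least $\eps q^{r-2}$ points has a triangle.
\end{theorem}

Over prime fields this leaves open the ranks from $5$ to $13$. The proof does not save a power of $q$, and it does not give a rank bound that is independent of $h$.

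The columns of a parity-check matrix of a code with minimum distance at least four form a cap, so we have the following consequence.

\begin{corollary}
For fixed $r\ge 14$ and primes $p\to\infty$, a linear code over $\GF(p)$ with redundancy $r$ and minimum distance at least four has length $o(p^{r-2})$.
\end{corollary}

Ebert~\cite{Ebert} showed that $\PG(3,q)$ can be partitioned into $q+1$ caps. By applying Theorem~\ref{main} to a largest colour class, we see that nothing comparable is possible in $\PG(13,p)$.

\begin{corollary}
For each real $c>0$, if $p$ is a sufficiently large prime, then every colouring of the points of $\PG(13,p)$ with at most $cp$ colours has a monochromatic triangle.
\end{corollary}

One step of our proof resembles the idea behind Geelen and Kroeker's theorem on unavoidable flats~\cite{GK}, which they in turn took from Kelly~\cite{Kelly}. On three concurrent lines, collinearity is addition. A configuration that is closed under taking joins is therefore invariant under a translation, and over a prime field this forces full lines. In~\cite{GK} and its sequel~\cite{GKN} the field is fixed and the rank grows, while here it is the other way around.

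A cap has no triangles, and we work in the dual space. A cap with $\eps q^{r-2}$ points meets on the order of $q^2$ hyperplanes in the wrong number of points. We show that these hyperplanes, viewed as points, determine many triangles and are nearly closed under joins. A step resembling Kelly's argument, followed by additive combinatorics, then gives a translation that nearly preserves a measure concentrated on the cap, and this produces a long line in the cap.

\section{Secants of Thin Sets}

We first recall Kelly's argument in coordinates; compare \cite[Lemmas~2.1 and~2.2]{GK}. Write $[v]$ for the point spanned by a non-zero vector $v$. If $o$, $x$ and $y$ are independent, then the points $[x+ao]$, $[y+bo]$ and $[x+y+co]$ are collinear exactly when $c=a+b$. So, if a set of points on these three lines through $[o]$ has no two-point line, then its three sets of parameters are cosets of a non-trivial additive subgroup.

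The sets that we meet will not be closed in this exact sense. The purpose of this section is to prove a substitute, Lemma~\ref{secants}: for a suitable set of $O(q^2)$ points, almost all crossings between its secants occur in another set of $O(q^2)$ points.

Throughout the paper $h$ and $r$ are fixed, $R=2h+4$, and $r\ge 2R+2$. We let $q=p^h$, where $p$ runs through an increasing sequence of primes, and we let $V=\GF(q)^r$. A \emph{flat} is a subspace of $V$, and its rank is its dimension. Sets and functions may depend on $q$, but constants, and numbers that are said to be \emph{fixed}, do not. The notation $O$, $\Omega$, $\Theta$ and $o$ refers to $q\to\infty$, and we always take $q$ to be sufficiently large. For a function $g$ on a finite set, $\|g\|^2=\sum |g|^2$.

Let $\bK$ be the algebraic closure of $\GF(q)$. Given a set $P$ of points, choose a vector on each of them, and let $W_b(P)$ be the space of functions on $P$ obtained by evaluating forms of degree $b$ over $\bK$ at these vectors.

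When $b=1$, our first lemma is a quantitative Sylvester-Gallai theorem of the kind proved in~\cite{BDSS,DSW}. Its proof uses orders of vanishing along lines, which also underlie Lewko's recent Szemer\'edi-Trotter theorem for arbitrary fields~\cite{Lewko}.

\begin{lemma}\label{hilbert}
For positive integers $b$ and $k\le q^2$, let $P$ be a set of points, each of which is on at least $k$ lines containing at least $b+2$ points of $P$. Then $\dim W_b(P)\le 2(b+1)^{2h}|P|/k$.
\end{lemma}

\begin{proof}
Apply a generic linear map from $\bK^r$ to the space of linear forms in three variables, and let $\lambda_a$ be the image of the vector chosen on $a\in P$. Distinct points have independent images, as do non-collinear triples.

Let $\cV$ be the tensor product of $W_b(P)$ with the space of forms of degree $k-1$ in three variables. We regard $G\in \cV$ as a family of forms $(G_a:a\in P)$ in which each coefficient, as a function of $a$, belongs to $W_b(P)$. Let $\cV_m$ consist of those $G$ such that $\lambda_a^m$ divides $G_a$ for every $a\in P$. Then $\cV_0=\cV$ and $\cV_k=0$. Restricting each $G_a/\lambda_a^m$ to the line $\lambda_a=0$ shows that $\dim (\cV_m/\cV_{m+1})\le k|P|$.

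\begin{claim}
If the base-$p$ digits of $m$ sum to more than $b$, then $\cV_m=\cV_{m+1}$.
\end{claim}

\begin{proof}[Proof of claim.]
Let $G\in\cV_m$ and write $G_a=\lambda_a^mF_a$. Consider distinct points $a_0,\ldots,a_{b+1}\in P$ on a line $L$, and let $x_L\ne 0$ be a common zero of the forms $\lambda_{a_i}$. There are non-zero scalars $c_i$ such that $\sum_i c_ig(a_i)=0$ for all $g\in W_b(P)$, and hence $\sum_i c_iG_{a_i}=0$. Evaluating this identity at $x_L+y$ and taking the terms of degree $m$ in $y$ gives
$$\sum_i c_iF_{a_i}(x_L)\,\lambda_{a_i}^m=0.$$
Write $\lambda_{a_i}=\mu_i(X+t_iY)$, where $X$ and $Y$ are independent forms, the $\mu_i$ are non-zero, and the $t_i$ are distinct. Let $e_i=c_i\mu_i^mF_{a_i}(x_L)$. Then $\sum_i e_it_i^j=0$ whenever $p$ does not divide $\binom mj$.

Choose powers $p_1,\ldots,p_{b+1}$ of $p$, allowing $p^0$, so that no power is used more often than the corresponding digit of $m$. By Lucas's Theorem, the polynomial
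$$\phi(t)=\prod_{i=1}^{b+1}(t-t_i)^{p_i}=\prod_{i=1}^{b+1}(t^{p_i}-t_i^{p_i})$$
involves only exponents $j$ for which $p$ does not divide $\binom mj$. Thus $e_0\phi(t_0)=\sum_ie_i\phi(t_i)=0$, and so $F_{a_0}(x_L)=0$.

For a given $a_0$, the $k$ choices of $L$ give $k$ distinct points $[x_L]$ on the line $\lambda_{a_0}=0$. Since $F_{a_0}$ has degree less than $k$, it is divisible by $\lambda_{a_0}$.
\end{proof}

As $k\le p^{2h}$, at most $(b+1)^{2h}$ of the integers $0\le m<k$ have digit sum at most $b$. Therefore $\binom{k+1}2\dim W_b(P)=\dim \cV\le (b+1)^{2h}k|P|$.
\end{proof}

We obtain a lower bound on $\dim W_b(P)$ from the argument for joints due to Kaplan, Sharir and Shustin~\cite{KSS} and to Quilodr\'an~\cite{Quilodran}. The strategy of playing two such bounds against each other was used over the complex numbers by Dvir and Gopi~\cite{DG}.

\begin{lemma}\label{rich}
Let $P$ be a non-empty set of points, and let $\cL$ be a set of lines such that no rank-$R$ flat contains more than $k_0$ concurrent lines of $\cL$. Let $k>k_0\ge 0$ and $J\ge 3$ be real numbers. If there are at least $k|P|+J|\cL|$ incidences between $P$ and $\cL$, then $\min(k,q^2)\,J^4=O(|P|)$.
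\end{lemma}

\begin{proof}
Repeatedly delete a point that is on fewer than $k$ remaining lines, or a line that has fewer than $J$ remaining points. This destroys fewer than $k|P|+J|\cL|$ incidences, so a non-empty set $P'\subseteq P$ survives. At each point of $P'$ the surviving lines span a flat of rank at least $R+1$. Choose a linear map $\pi:\bK^r\to\bK^{R+1}$ that is surjective on the $\bK$-span of each of these flats, and let $b=\lceil J\rceil-2$.

Suppose that there is a non-zero form $G$ of degree at most $b$ such that $G\circ\pi$ vanishes on $P'$, and choose $G$ with least degree. Then $G\circ \pi$ vanishes identically on each surviving line, so every partial derivative of $G$ vanishes on $\pi(P')$. By the choice of $G$, these derivatives are zero. So $G$ is the $p$th power of a form of smaller degree, which is a contradiction.

Hence $\dim W_b(P')\ge\binom{b+R}{R}\ge (b+1)^{2h+4}/R!$. The result follows by applying Lemma~\ref{hilbert} to $P'$ and the integer $\min(\lceil k\rceil,q^2)$.
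\end{proof}

We call a set $S$ of points \emph{thin} if $|S|=O(q^2)$ and the largest number of points of $S$ in a rank-$R$ flat is $o(q)$. Note that the union of two thin sets is thin. The \emph{secant function} of $S$ assigns to each point $\eta$ the number $s(\eta)$ of ordered pairs of distinct points of $S$ that span a line through $\eta$.

\begin{lemma}\label{secants}
If $S$ is a thin set with secant function $s$, then $\|s\|=O(q^3)$. Moreover, for each fixed $\delta>0$ there is a set $Y$ of $O(q^2)$ points such that $\sum_{\eta\notin Y}s(\eta)^2\le\delta q^6$.
\end{lemma}

\begin{proof}
Let $\theta q$ be the largest number of points of $S$ in a rank-$R$ flat, so $\theta=o(1)$. Let $m$ be a power of two with $2\le m\le\theta q$; the constants below do not depend on $m$. Let $\cL_m$ be the set of lines $L$ with $m\le|L\cap S|<2m$, let $n=|\cL_m|$, and let $d_m(\eta)$ be the number of these lines through $\eta$. Concurrent lines share only one point. So $d_m(\eta)\le 2|S|/m$, and no rank-$R$ flat contains more than $k_0=2\theta q/m$ concurrent lines of $\cL_m$.

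Let $\delta_m=m^3n/q^4$. If $m\le 4$, then $\delta_m=O(1)$. For $m\ge 8$, apply Lemma~\ref{rich} with $P=S$, $J=m/2$ and $k=mn/(2|S|)=O(q^2)$. Either $k\le k_0$ or $km^4=O(q^2)$. In all cases
\begin{equation}\label{delta}
\delta_m=O(m^{-2}+m/q),\qquad\text{and so}\qquad \sum_m\sqrt{\delta_m}=O(1).
\end{equation}

Now let $k>2k_0$, and suppose that $T=\{\eta: k\le d_m(\eta)<2k\}$ is non-empty; thus $km=O(q^2)$. Apply Lemma~\ref{rich} to $T$ with parameters $k/2$ and $J=k|T|/(2n)$. Either $J<3$ or $kJ^4=O(|T|)$, so $k^2|T|=O(nk+n^{4/3}k^{1/3})$. It follows that
$$m^4k^2|T|=O\big((km/q^2)^{1/3}\,\delta_m\,q^6\big).$$
Since $\sum_\eta d_m(\eta)=(q+1)n$, the points with $d_m(\eta)\le 4k_0$ contribute $O(\theta\delta_mq^6)$ to the sum of $m^4d_m(\eta)^2$. Summing over a geometric sequence of values of $k$, we get
\begin{equation}\label{tail}
\sum_{\eta\,:\,d_m(\eta)\le\kappa q^2/m}\big(m^2d_m(\eta)\big)^2=O\big((\kappa^{1/3}+\theta)\,\delta_m\,q^6\big),
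\end{equation}
uniformly in $\kappa>0$.

We have $s\le\sum_m4m^2d_m$. Taking $\kappa$ to be a large constant in \eqref{tail}, and using \eqref{delta} and the triangle inequality, gives $\|s\|=O(q^3)$. Next let $\kappa$ be a small constant, and let $Y=\{\eta:s(\eta)>\kappa q^2/2\}$. The bound on $\|s\|$ gives $|Y|=O(q^2)$. Since $s\ge m^2d_m/2$, each $\eta\notin Y$ satisfies $d_m(\eta)\le\kappa q^2/m$ for all $m$. So, in the same way, $\sum_{\eta\notin Y}s(\eta)^2=O((\kappa^{1/3}+\theta)q^6)$, which is at most $\delta q^6$ for a suitable $\kappa$.
\end{proof}

\section{Unbalanced Hyperplanes}

For the rest of the paper, $\ell\ge 2$ is a fixed integer, and $A$ is a set of $\Omega(q^{r-2})$ points with at most $\ell$ on any line. Following Meshulam~\cite{Meshulam}, we count triangles by Fourier analysis and, like Bateman and Katz~\cite{BK}, we study the structure of the set of large Fourier coefficients. In this section we show that this set is essentially thin.

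Let $\tA$ be the set of non-zero vectors that span points of $A$, let $\alpha=|\tA|/q^r$, and let $f=1_{\tA}/\alpha$. An affine line of $V$ that avoids the origin contains at most $\ell$ vectors of $\tA$. By partitioning into parallel lines, we see that $\tA$ has density $O(1/q)$ in every affine subspace of dimension at least two. Thus $\alpha=\Theta(1/q)$, and
\begin{equation}\label{average}
\text{$f$ has average $O(1)$ on each affine subspace of dimension $\ge 2$.}
\end{equation}

Let $\psi$ be a non-trivial additive character of $\GF(q)$, and let $\ip{\cdot}{\cdot}$ be the standard bilinear form on $V$. We use $\bE$ for averages. For points $\xi=[v]$ and $[x]$, define
$$\chi_\xi([x])=\sum_{t\ne0}\psi(t\ip vx)\qquad\text{and}\qquad w(\xi)=\bE_{a\in A}\,\chi_\xi(a).$$
The function $\chi_\xi$ is $q-1$ on the hyperplane $\xi^\perp$ and is $-1$ elsewhere. So $w(\xi)=q|A\cap\xi^\perp|/|A|-1$. For $v\neq 0$, the Fourier coefficient $\hat f(v)=\bE_{x\in V}f(x)\psi(-\ip vx)$ equals $w([v])/(q-1)$.

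A \emph{third point} for two distinct points $\xi_1$ and $\xi_2$ is any other point on the line that they span. Let $\sigma(\xi_1,\xi_2)$ be the sum of $w$ over these third points. Finally, for $\tau>0$, let $\Sigma_\tau=\{\xi:|w(\xi)|\ge\tau\}$.

\begin{lemma}\label{basic}
The following hold.
\begin{itemize}
\item[(i)] Both $w$ and $\sigma$ are $O(1)$.
\item[(ii)] We have $\|w\|=O(q)$, and $\sum_{\xi\subseteq U}w(\xi)^2=O(q)$ for every flat $U\ne V$.
\item[(iii)] If $w$ has constant sign on a set $S\subseteq\Sigma_\tau$, then the sum of $\sigma$ over the ordered pairs of distinct points of $S$ is at least $\tau^2|S|^2-O(q|S|)$.
\end{itemize}
\end{lemma}

\begin{proof}
The product $\chi_{\xi_1}\chi_{\xi_2}$ is the sum of $\chi_\eta$ over the third points $\eta$, so $\sigma(\xi_1,\xi_2)=\bE_A\chi_{\xi_1}\chi_{\xi_2}$. By \eqref{average}, a flat of corank $j\le 2$ contains $O(q^{-j}|A|)$ points of $A$. This gives (i), as well as $\bE_A\chi_\xi^2=O(q)$. Now (iii) follows by expanding the inequality $\bE_A(\sum_{\xi\in S}\chi_\xi)^2\ge(\sum_{\xi\in S}w(\xi))^2$.

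By Parseval's identity, $\sum_v|\hat f(v)|^2=1/\alpha=O(q)$, so $\|w\|=O(q)$. For the rest of (ii) we may assume that $U=z^\perp$ for a non-zero vector $z$. Then $\sum_{v\in U}|\hat f(v)|^2$ is the mean square of the averages of $f$ on the $q^{r-1}$ affine lines parallel to $z$. One of these averages is $O(q)$ and the others are $O(1)$. So the mean square is $O(1)$, which gives (ii).
\end{proof}

For fixed $\tau$, then, $\Sigma_\tau$ has $O(q^2)$ points, and $O(q)$ of them lie in any proper flat. We need to replace $O(q)$ with $o(q)$ for flats of rank $R$.

We will use one tool from additive combinatorics. The \emph{energy} of a set $X$ in an abelian group is the number of solutions to $x_1+x_2=x_3+x_4$ in $X$. A \emph{proper coset progression} of \emph{dimension} $d$ is a set
\begin{equation}\label{progression}
P=x_0+H+\{n_1y_1+\cdots+n_dy_d\,:\,0\le n_i<N_i\},
\end{equation}
where $H$ is a subgroup, the $n_i$ range over the integers, and $|P|=|H|N_1\cdots N_d$. The following combines the Balog-Szemer\'edi-Gowers Theorem~\cite{BS,Gowers} with Green and Ruzsa's extension of Freiman's Theorem~\cite{GR}; see~\cite{TV} for the passage to proper progressions.

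\begin{ast}
For each $\delta>0$ there is a constant $C$ such that, if $X$ is a non-empty subset of a finite abelian group with energy at least $\delta|X|^3$, then there is a proper coset progression $P$ of dimension at most $C$ with $|P|\le C|X|$ and $|X\cap P|\ge|X|/C$.
\end{ast}

We first exclude the possibility that $w$ is large on many flats with a common hyperplane.

\begin{lemma}\label{pencil}
There is no flat $W$, with rank between $1$ and $R-1$, that is a hyperplane of each of $\Omega(q)$ distinct flats $U_i$ such that the sum of $w(\xi)^2$ over the points of $U_i$ outside $W$ is $\Omega(q)$.
\end{lemma}

\begin{proof}
Suppose otherwise. Keep $\Theta(q)$ of the flats, and write $U_i=W+[v_i]$. By Lemma~\ref{basic}(ii), each proper flat contains only $O(1)$ of the flats $U_i$.

For a coset $Z$ of $W^\perp$, let $a_Z(i,t)=\bE_{x\in Z}f(x)\psi(-t\ip{v_i}x)$. For $x\in Z$, the sum $\sum_ta_Z(i,t)\psi(t\ip{v_i}x)$ is the average of $f$ on $x+U_i^\perp$, so it is $O(1)$ by \eqref{average}. In particular $\sum_t|a_Z(i,t)|^2=O(1)$. On the other hand, Parseval's identity on $V/W^\perp$ gives
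$$\bE_Z\sum_{t\ne0}|a_Z(i,t)|^2=\sum_{v\in U_i\setminus W}|\hat f(v)|^2=\Omega(1).$$
There are at least $q$ cosets, so we can choose $Z\ne W^\perp$ such that $a=a_Z$ satisfies
\begin{equation}\label{mass}
\sum_i\sum_{t\ne0}|a(i,t)|^2=\Omega(q).
\end{equation}

\begin{claim}
We have $\sum_i\sum_{t\ne0}|a(i,t)|^4=\Omega(q)$.
\end{claim}

\begin{proof}[Proof of claim.]
Fix $0<\eps<1$; the constants below do not depend on $\eps$. Let $g_i(x)$ be the sum of $a(i,t)\psi(t\ip{v_i}x)$ over those $t\ne0$ with $|a(i,t)|\le\eps$, and let $g=\sum_ig_i$. These are real functions on $Z$. The terms omitted from $g_i$ have total absolute value $O(1/\eps)$, so $g_i=O(1/\eps)$.

Consider a term $\bE_Z\,g_{i_1}g_{i_2}g_{i_3}g_{i_4}$ of $\bE_Z\,g^4$, where the average is now over the vectors of $Z$. It vanishes unless there are non-zero scalars $t_j$ with $\sum_jt_jv_{i_j}\in W$. There are $O(q^2)$ quadruples for which the $v_{i_j}$ have rank at most two modulo $W$, and each contributes $O(\eps^{-4})$. There are $O(q^3)$ quadruples of rank three. For these the relation is unique up to scaling, so, by the Cauchy-Schwarz inequality, each contributes at most
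$$\sum_{t\ne0}\eps^2\,|a(i_1,tt_1)|\,|a(i_2,tt_2)|=O(\eps^2).$$
Thus $\bE_Z\,g^4=O(\eps^2q^3)$.

Since $f=O(q)$ and $\bE_Zf=O(1)$, we have $\bE_Zf^{4/3}=O(q^{1/3})$. H\"older's inequality now gives $\bE_Zfg=O(\sqrt\eps\,q)$. But $\bE_Zfg$ is exactly the contribution to \eqref{mass} of the terms with $|a(i,t)|\le\eps$. For small $\eps$, the other terms therefore contribute $\Omega(q)$, and the claim follows.
\end{proof}

The vectors $tv_i$ with $t\neq 0$ are distinct modulo $W$. So $X=\tA\cap Z$ has energy at least $\alpha^4|Z|^3\sum_i\sum_{t\ne0}|a(i,t)|^4=\Omega(|Z|^3/q^3)$. As $|X|=O(|Z|/q)$, the energy is $\Omega(|X|^3)$, and also $|X|\to\infty$. By the Additive Structure Theorem, $X$ contains $\Omega(|P|)$ vectors of a proper coset progression $P$ of bounded dimension, where $|P|\to\infty$.

Since $p\to\infty$, we can partition $P$ into arithmetic progressions whose lengths tend to infinity. As $Z$ avoids the origin, each of these contains at most $\ell$ vectors of $X$. So $|X\cap P|=o(|P|)$, which is a contradiction.
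\end{proof}

The general case reduces to this one.

\begin{lemma}\label{thin}
For each fixed $\tau>0$, one can delete $o(q^2)$ points from $\Sigma_\tau$ to leave a thin set.
\end{lemma}

\begin{proof}
We treat the positive and negative parts of $\Sigma_\tau$ separately; let $S$ be one of them. We prove, by induction on $\rho\le R$, that after deleting $o(q^2)$ points each rank-$\rho$ flat contains $o(q)$ points of $S$. This is trivial for $\rho=1$. So let $\rho\ge2$, and assume that each flat of smaller rank contains $o(q)$ points of $S$.

Fix $\theta>0$, and take a maximal family of disjoint subsets $E_i\subseteq S$ of size $\lceil\theta q\rceil$, each lying in a rank-$\rho$ flat $U_i$. Deleting these sets leaves fewer than $\theta q$ points in each rank-$\rho$ flat. It suffices to show that the family has $o(q)$ members, since we can then let $\theta$ tend to zero slowly. Suppose not. After passing to a subsequence of the primes, the family has $\Theta(q)$ members. A proper flat contains $O(q)$ points of $S$, so it contains $U_i$ for only $O(1)$ indices $i$. In particular, we may assume that the $U_i$ are distinct. Call $i$ and $j$ \emph{adjacent} if $U_i\cap U_j$ has rank $\rho-1$.

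\begin{claim}
There are $\Omega(q^2)$ adjacent pairs.
\end{claim}

\begin{proof}[Proof of claim.]
Otherwise we may pass to a subsequence on which there are $o(q^2)$. Call $(\xi_1,\xi_2)\in E_i\times E_j$ \emph{typical} if $i$ and $j$ are not adjacent, $\xi_1$ is not in $U_j$, and $\xi_2$ is not in $U_i$. For $i\ne j$ the flat $U_i\cap U_j$ has $o(q)$ points of $S$, so only $o(q^4)$ pairs are not typical. Let $s_{ij}(\eta)$ be the number of typical pairs in $E_i\times E_j$ having $\eta$ as a third point, and let $s'=\sum_{i,j}s_{ij}$. By parts (i) and (iii) of Lemma~\ref{basic}, $\sum_\eta w(\eta)s'(\eta)=\Omega(q^4)$. So $\|s'\|=\Omega(q^3)$, by part (ii).

If $(\xi_1,\xi_2)$ is counted by $s_{ij}(\eta)$, then $\xi_1$ lies in $U_i\cap(U_j+\eta)$, which has rank less than $\rho$. Moreover, $\xi_2$ is the only point of $U_j$ on the line through $\xi_1$ and $\eta$. Thus $s_{ij}=o(q)$.

Now let $U=U_i+U_j$, which contains the support of $s_{ij}$. We show that $\sum_{\eta\subseteq U}s'(\eta)=O(q^3)$. There are $O(q^2)$ pairs of points of $S$ in $U$, each having $q-1$ third points. A pair with exactly one point in $U$ has no third point in $U$. A pair $(\xi_1,\xi_2)$ with neither point in $U$ has at most one, and it has none unless $\xi_2$ lies in $U+\xi_1$. That flat has rank at most $2R+1<r$, so this happens for $O(q^3)$ pairs.

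Therefore $\|s'\|^2=\sum_{i,j}\sum_\eta s_{ij}(\eta)s'(\eta)=o(q^6)$, which is a contradiction.
\end{proof}

By the claim and convexity, there are distinct indices $i$ and $j$ with $\Omega(q)$ common neighbours $k$. If $U_k\cap U_i\ne U_k\cap U_j$, then $U_k\subseteq U_i+U_j$, and this holds for only $O(1)$ indices $k$. For every other common neighbour, $W=U_i\cap U_j$ is a hyperplane of $U_k$. Since $W$ contains only $o(q)$ points of $E_k$, this contradicts Lemma~\ref{pencil}.
\end{proof}

\section{Proof of the Main Theorem}

Lemmas~\ref{secants} and~\ref{thin} allow us to find additive structure in $\Sigma_\tau$. Doing so gives more than a single triangle: the set $A$ has asymptotically as many triangles as a random set of the same size. Theorem~\ref{main} follows by taking $\ell=2$ in the next result. The hypotheses can be satisfied when $\ell=r-1$, for example by the elements of norm one in $\GF(q^{r-1})$, viewed as points of an affine geometry.

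\begin{theorem}\label{count}
Fix integers $h\ge1$, $\ell\ge2$ and $r\ge4h+10$, and let $q=p^h$ for primes $p\to\infty$. If $A$ is a set of $\Omega(q^{r-2})$ points of $\PG(r-1,q)$ with at most $\ell$ on any line, then $A$ contains $(1+o(1))\,|A|^3/(6q^{r-2})$ triangles.
\end{theorem}

\begin{proof}
The number of solutions to $x+y+z=0$ in $\tA$ is
$$q^{2r}\alpha^3\sum_v\hat f(v)^3=\frac{(q-1)^3|A|^3}{q^r}\Big(1+\frac1{(q-1)^2}\sum_\xi w(\xi)^3\Big).$$
Each triangle accounts for $6(q-1)$ solutions, and there are $O(q^2|A|)$ others. So it suffices to prove that $\sum_\xi|w(\xi)|^3=o(q^2)$. By Lemma~\ref{basic}, this sum is $O(\tau q^2+|\Sigma_\tau|)$. Hence we need only show that $|\Sigma_\tau|=o(q^2)$ for each fixed $\tau>0$.

Suppose that this fails for some $\tau$. By Lemma~\ref{thin}, after passing to a subsequence, there is a thin set $S_0\subseteq\Sigma_\tau$ of size $\Theta(q^2)$ on which $w$ has constant sign. Let $s_0$ be its secant function.

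\begin{claim}\label{capture}
For each fixed $\eps>0$ there is a thin set $S\supseteq S_0$ such that $\sum_{\eta\notin S}|w(\eta)|\,s_0(\eta)\le\eps q^4$.
\end{claim}

\begin{proof}[Proof of claim.]
Apply Lemma~\ref{secants} to $S_0$. Since $\|w\|=O(q)$, we can choose $\delta$ so that the points outside $Y$ contribute at most $\eps q^4/3$ to $\sum|w|s_0$. The points of $Y\setminus\Sigma_{\tau'}$ contribute at most $\tau'|Y|^{1/2}\|s_0\|$, which is at most $\eps q^4/3$ for a small fixed $\tau'$. By Lemma~\ref{thin}, some thin set $S\supseteq S_0$ contains all but $o(q^2)$ points of $\Sigma_{\tau'}$. These exceptional points contribute $o(q)\|s_0\|=o(q^4)$.
\end{proof}

By Lemma~\ref{basic}(iii), the sum of $\sigma$ over the pairs in $S_0$ is $\Omega(q^4)$. Let $S_1$ be given by Claim~\ref{capture} for a small $\eps$. The pairs with no third point in $S_1$ contribute at most $\eps q^4$ to the sum, and each other pair contributes $O(1)$. So $\Omega(q^4)$ pairs in $S_0$ have a third point in $S_1$.

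We use these third points to choose coordinates. There is a constant $\gamma>0$ such that at least $\gamma q^2$ points of $S_0$ each belong to at least $\gamma q^2$ such unordered pairs. Choose a vector $o$ on each of these points, and call these vectors \emph{centres}. For each centre $o$, by scaling, we obtain a set $X_o$ of at least $\gamma q^2$ vectors, spanning distinct points other than $[o]$, such that
$$[x]\in S_0\quad\text{and}\quad[x+o]\in S_1\qquad\text{for all }x\in X_o.$$
An \emph{$o$-triple} is a triple $(x,y,\lambda)$, where $x$ and $y$ are distinct vectors in $X_o$ and $\lambda$ is a non-zero scalar. Its \emph{mass} is $|w([x+\lambda y])|$.

The next claim is the step that resembles Kelly's argument. It says that, in these coordinates, the triangles that matter are described by a bounded number of linear equations.

\begin{claim}\label{kelly}
For each fixed $\eps>0$ there is a constant $K$ such that at least two thirds of the centres $o$ have the following property. There are a set $\Lambda$ of at most $K$ non-zero scalars and a set $B$ of at most $Kq^2$ vectors such that the $o$-triples with $\lambda\notin\Lambda$ or $x+\lambda y\notin B$ have total mass at most $\eps q^4$.
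\end{claim}

\begin{proof}[Proof of claim.]
By Claim~\ref{capture}, there is a thin set $S\supseteq S_1$ such that, for every centre $o$, the $o$-triples with $[x+\lambda y]\notin S$ have total mass at most $\eps q^4/2$. Let $s$ be the secant function of $S$. Fix a small $\delta>0$, and let $Y$ be given by Lemma~\ref{secants} for $S$ and $\delta$.

A \emph{configuration} consists of a centre $o$ and an $o$-triple $(x,y,\lambda)$ such that $z=x+\lambda y$ spans a point of $S$. It is determined by the points $[o]$, $[x]$, $[y]$ and $[z]$. These four points are collinear in at most $(q+1)\sum_{\xi\in S}s(\xi)=O(q^5)$ configurations. In any other configuration, the lines joining $[o]$ to $[x]$, $[y]$ and $[z]$ are three distinct lines in a plane. We find one more point on each of them from the identities
\begin{align*}
x-\lambda o&=z-\lambda(y+o),\\
\lambda y-o&=z-(x+o),\\
z+o&=(x+o)+\lambda y.
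\end{align*}
Each identity exhibits its point as the intersection of two lines spanned by pairs in $S$, and these pairs determine the configuration. For example, the first uses $([x],[o])$ and $([z],[y+o])$, and we recover $[y]$ by intersecting the line through $[x]$ and $[z]$ with the line through $[o]$ and $[y+o]$. In the other two cases we recover $[x]$ similarly. So there are at most $3\sum_{\eta\notin Y}s(\eta)^2\le3\delta q^6$ such configurations in which one of the three new points lies outside $Y$.

Fix a large $M$, and call a pair of distinct points of $S$ \emph{crowded} if its line has more than $M$ points of $Y$. There are at most $\sum_{\eta\in Y}s(\eta)/M=O(q^4/M)$ crowded pairs. Let $c(\xi)\le|S|$ be the number of points that form a crowded pair with $\xi$. The number of configurations in which $[o]$ forms a crowded pair with one of $[x]$, $[y]$ and $[z]$ is at most
$$3\sum_{\xi\in S}c(\xi)s(\xi)\le3\,\|s\|\Big(|S|\sum_{\xi\in S}c(\xi)\Big)^{1/2}=O(q^6/\sqrt M).$$

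Call a configuration \emph{good} if it is not one of the exceptions counted so far. For suitable $M$, at most $4\delta q^6$ configurations are not good. So at least two thirds of the centres belong to at most $12\delta q^4/\gamma$ configurations that are not good. Let $o$ be such a centre.

For $x\in X_o$, let $\Lambda_x$ be empty if $[o]$ and $[x]$ form a crowded pair, and otherwise let $\Lambda_x=\{\lambda\ne0:[x-\lambda o]\in Y\}$. Then $|\Lambda_x|\le M$. In a good configuration, $\lambda\in\Lambda_x$ and $\lambda^{-1}\in\Lambda_y$. Let $\Lambda$ be the set of scalars $\lambda\neq 0$ such that $\lambda^{-1}\in\Lambda_y$ for at least $\delta q^2/M$ vectors $y\in X_o$. Then $|\Lambda|\le M^2|S_0|/(\delta q^2)$, which is bounded. By choosing $x$, then $\lambda$, and then $y$, we see that at most $\delta q^2|S_0|$ good configurations with centre $o$ have $\lambda\notin\Lambda$.

Let $B$ be the set of vectors $z$ such that $[z]\in S\setminus\{[o]\}$, the pair $[o],[z]$ is not crowded, and $[z+o]\in Y$. Then $|B|\le M|S|$, and $x+\lambda y\in B$ in each good configuration with centre $o$.

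Thus at most $12\delta q^4/\gamma+\delta q^2|S_0|$ configurations with centre $o$ have $\lambda\notin\Lambda$ or $x+\lambda y\notin B$. Since $w=O(1)$, their total mass is at most $\eps q^4/2$, provided that $\delta$ was chosen small enough.
\end{proof}

\begin{claim}\label{measure}
There are a proper coset progression $P\subseteq V$ of bounded dimension and size $O(q^2)$, a non-empty set $X\subseteq P$, and a constant $\beta>0$ such that the function $g(a)=\sum_{x\in X}\psi(\ip xa)$ on $V$ satisfies $\|g1_{\tA}\|\ge\beta\|g\|$.
\end{claim}

\begin{proof}[Proof of claim.]
We use Claim~\ref{kelly} twice. First take $\eps=\tau^2\gamma^2/2$, and let $o$ be a centre with the stated property. By Lemma~\ref{basic}(iii), the $o$-triples have total mass at least $\tau^2\gamma^2q^4-O(q^3)$. So, for some $\lambda\ne0$, there are $\Omega(q^4)$ pairs $x,y\in X_o$ with $x+\lambda y\in B$. As $|B|=O(q^2)$, there are $\Omega(q^6)$ solutions to $x-x'=\lambda(y'-y)$ in $X_o$. By the Cauchy-Schwarz inequality, $X_o$ has energy $\Omega(q^6)$. The Additive Structure Theorem gives a proper coset progression $P_o$, of bounded dimension and size $O(q^2)$, with $|X_o\cap P_o|\ge\gamma'q^2$. The constant $\gamma'>0$ and the implied constants do not depend on $o$.

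Now take $\eps=(\tau\gamma')^2/2$, and choose a centre $o$ that has the property for both values of $\eps$. Let $P=P_o$ and $X=X_o\cap P$. By Lemma~\ref{basic}(iii), the sum of $w([x+\lambda y])$ over the $o$-triples with $x,y\in X$ is at least $2\eps q^4-O(q^3)$. The triples with $\lambda\notin\Lambda$ contribute at most $\eps q^4$. So there is a single $\lambda\ne0$ such that
$$\sum_{x,y\in X,\ x\ne y}w([x+\lambda y])=\Omega(q^4).$$
For $v\ne0$ we have $\sum_{a\in\tA}\psi(\ip va)=|A|\,w([v])$. The terms with $x=y$ contribute only $O(q^3|A|)$ to the following sum, and so
$$\Big|\sum_{a\in\tA}g(a)g(\lambda a)\Big|=\Omega(q^4|A|)=\Omega(q^{r+2}).$$
Since $\lambda\tA=\tA$, the left side is at most $\|g1_{\tA}\|^2$. The claim follows, because $\|g\|^2=q^r|X|=O(q^{r+2})$.
\end{proof}

It remains to find the translation. Write $P$ as in \eqref{progression}, let $N=\lceil12/\beta^2\rceil$, and fix an integer $D\ge 1+4\pi dN/\beta$. There are $q^r/|H|$ vectors $u$ such that $\psi(\ip vu)=1$ for all $v\in H$. For each $i$, divide the unit circle into $DN_i$ equal arcs, and classify these vectors $u$ by the arcs containing the numbers $\psi(\ip{y_i}u)$. There are $D^d|P|/|H|<q^r/|H|$ classes, so two of the vectors lie in the same class. Their difference $u\ne0$ satisfies
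$$|\psi(\ip{x-x_0}{ju})-1|\le 2\pi dN/D\le\beta/2$$
for all $x\in P$ and $1\le j\le N$. By Parseval's identity, the function $a\mapsto g(a+ju)-\psi(\ip{x_0}{ju})g(a)$ has norm at most $\beta\|g\|/2$. Hence, by Claim~\ref{measure},
$$\sum_{j=1}^N\ \sum_{a\in\tA+ju}|g(a)|^2\ge N\frac{\beta^2}4\|g\|^2\ge3\|g\|^2.$$

Since $N<p$, the vectors $u,2u,\ldots,Nu$ are distinct. So a vector outside the span of $u$ belongs to at most $\ell$ of the sets $\tA+ju$. The $q$ vectors in the span of $u$ contribute at most $Nq|X|^2=o(\|g\|^2)$ to the double sum. Therefore the double sum is at most $(\ell+o(1))\|g\|^2$, which is a contradiction when $\ell=2$. For general $\ell$, the same argument with $N=\lceil4(\ell+1)/\beta^2\rceil$ gives the lower bound $(\ell+1)\|g\|^2$, and again we have a contradiction.
\end{proof}

\end{document}
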